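\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Conjecture}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cP{\mathcal P}
\DeclareMathOperator{\JR}{JR}

\begin{document}

\title[Intermediate values of Julia Robinson numbers]
{On totally real rings of integers: intermediate values and level sets related to a problem of Julia Robinson}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Julia Robinson left open in 1962 whether, for the ring of integers of a totally real field, there is always a smallest interval $(0,t)$ containing infinitely many full sets of conjugates. We show that there is not, and we determine all the possibilities: every real $t\geq4$ occurs as the infimum of such endpoints, both as an attained and as an unattained one. The proof rests on the growth rate of the number of field extensions whose narrowest new integer has prescribed width. By a separate argument we also show that the natural numbers are first-order definable in every ring of totally real algebraic integers.
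\end{abstract}

\maketitle

\section{Introduction}
\subsection{Julia Robinson numbers: intermediate values and level sets}
Let $R$ be a ring of totally real algebraic integers. For $t\in(0,\infty]$, denote by $R_t$ the set of $x\in R$ whose conjugates all lie in $(0,t)$, and put
\[
A(R)=\{t\in(0,\infty]: R_t\text{ is infinite}\},\qquad \JR(R)=\inf A(R).
\]
The set $A(R)$ is an interval containing $\infty$, and it lies in $[4,\infty]$ by Kronecker's theorem (see Section \ref{boxes}). Its infimum is called the \emph{Julia Robinson number} of $R$. Let $\cO_K$ be the ring of integers of a totally real field $K$, possibly of infinite degree over $\Q$. In \cite{JR62}, J. Robinson proved that the natural numbers are first-order definable in $\cO_K$ whenever $A(\cO_K)$ has a least element. She checked this condition for the field of all totally real numbers, where $A(\cO_K)=[4,\infty]$, and for $\Q(\sqrt2,\sqrt3,\sqrt5,\ldots)$, where $A(\cO_K)=\{\infty\}$. She left open the \emph{smallest interval problem: does $A(\cO_K)$ have a least element for every totally real field $K$?}

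For a long time $4$ and $\infty$ were the only known values. Vidaux and Videla \cite{VV15} found rings generated by nested square roots with $4<\JR(R)<\infty$, and for infinitely many of them the infimum is not attained. These are subrings of rings of integers, and the obstacle in passing to $\cO_K$ is to control the integral closure. Castillo, Vidaux and Videla \cite{CVV20} constructed fields for which $A(\cO_K)$ is neither $[4,\infty]$ nor $\{\infty\}$; see also \cite{VV24}. Gillibert and Ranieri \cite{GR19} obtained an unbounded set of finite values of $\JR(\cO_K)$. To our knowledge, only countably many values have been found, and no field has been shown to violate Robinson's condition.

We answer the smallest interval problem in the negative, and show that Kronecker's bound is the only restriction on $A(\cO_K)$.

\begin{thm}\label{main}
For every real number $t\geq4$ there are totally real fields $K$ and $K'$ such that
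\[
A(\cO_K)=(t,\infty]\qquad\text{and}\qquad A(\cO_{K'})=[t,\infty].
\]
Both can be chosen to contain any given totally real number field.
\end{thm}

Together with $A(\Z)=\{\infty\}$, this gives the complete list of the sets $A(\cO_K)$.

It is not hard to adjoin to a number field an integer whose conjugates lie in a given interval of length greater than $4$. The difficulty is that other integers, with conjugates in a shorter interval, may come with it. To measure this, define the \emph{width} $w(x)$ of a totally real algebraic number as the difference between its largest and smallest conjugates over $\Q$. For totally real number fields $F\subsetneq L$, put
\[
w(L/F)=\min\{w(\beta):\beta\in\cO_L\setminus F\}.
\]
For a prime $p$, let $\cE_p(F)$ be the set of totally real fields $L\supset F$ with $[L:F]=p$. Our second theorem gives the size of the level sets of $w(\cdot/F)$.

\begin{thm}\label{level}
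Let $F$ be a totally real number field of degree $d$, and let $4\leq s<t<\infty$. Then, as $p$ tends to infinity through the primes,
\begin{equation}\label{rate}
\frac1{p^2}\log\#\{L\in\cE_p(F): s<w(L/F)<t\}\longrightarrow\frac d2\log\frac t4 .
\end{equation}
The limit is unchanged if we count only the fields generated over $F$ by an algebraic integer whose conjugates all lie in a prescribed open interval of length $t$.
\end{thm}

Theorem \ref{main} follows from Theorem \ref{level} through the next statement, which lets us prescribe the small integers of a tower one step at a time.

\begin{thm}\label{tower}
Let $F_0$ be a totally real number field. For $n\geq1$, let $I_n$ be a bounded open interval and let $4\leq s_n<|I_n|$. There is a tower of totally real number fields $F_0\subsetneq F_1\subsetneq F_2\subsetneq\cdots$ such that, for every $n\geq1$,
\begin{enumerate}
\item $F_n=F_{n-1}(\alpha_n)$ for an algebraic integer $\alpha_n$ whose conjugates all lie in $I_n$;
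\item every $\beta\in\cO_{F_n}\setminus F_{n-1}$ satisfies $w(\beta)>s_n$.
\end{enumerate}
Such towers give continuum many pairwise non-isomorphic fields $K=\bigcup_nF_n$.
\end{thm}

\begin{rem}\label{method}
The plan of the proof has a parallel in the work of Chang, Li and Wu \cite{CLW24} on dimensions of orbit closures. There, the points of complexity at most $\alpha$ form a set of dimension at most $\alpha$, and the level set of $\alpha$ reaches this bound. The exact value $\alpha$ is produced by a nested construction, whose $n$-th stage has complexity in a window just above $\alpha$, the windows shrinking to $\alpha$. Here $w(L/F)$ takes the place of orbit complexity, and the growth rate \eqref{rate} takes the place of dimension. Since this rate increases strictly with $t$, every window is occupied, and we never have to compute a ring of integers. No theorem of \cite{CLW24} is used. In fixed degree, fields without small generators were obtained by a comparison of counts in \cite{VW15}.
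\end{rem}

\subsection{Two further consequences}
We record two other choices of the windows in Theorem \ref{tower}.

\subsubsection{The isolation property}
Vidaux and Videla \cite{VV15} introduced a substitute for Robinson's condition. A ring $R$ for which $A(R)$ has no least element has the \emph{isolation property} if there is $M>\JR(R)$ such that $R_M\setminus R_u$ is finite for every $u>\JR(R)$. Both conditions can fail at once.

\begin{cor}\label{neither}
For every real $t\geq4$ there is a totally real field $K$ such that $R=\cO_K$ satisfies $A(R)=(t,\infty]$, and $R_v\setminus R_u$ is infinite whenever $t\leq u<v$. In particular, $R$ does not have the isolation property.
\end{cor}

\subsubsection{Northcott numbers for the house}
The \emph{house} of an algebraic number is the largest modulus of its conjugates. The \emph{Northcott number} of a ring for the house is the infimum of those $u$ for which the ring has infinitely many elements of house less than $u$. Pazuki, Technau and Widmer \cite{PTW22} realised every $t\geq1$ as the Northcott number of a ring of integers, and they obtained the analogues of the phenomena above for the house. Their fields are generated by radicals and are not totally real. For totally real rings the Northcott number is at least $2$, again by Kronecker's theorem.

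\begin{cor}\label{house}
Every real $t\geq2$ is the Northcott number for the house of the ring of integers of a totally real field.
\end{cor}

\subsection{Definability of the natural numbers}
A positive answer to the smallest interval problem would have shown that $\N=\{1,2,\ldots\}$ is definable in $\cO_K$ for all totally real $K$. Theorem \ref{main} and Corollary \ref{neither} show that this cannot be obtained from the criteria of \cite{JR62} and \cite{VV15}. A criterion of another kind is due to Mazur, Rubin and Shlapentokh \cite{MRS24}. It covers $\cO_K$ when some positive integer divides the degree of no number field in $K$. For totally imaginary quadratic extensions of totally real fields, Springer \cite{Spr24} proved undecidability under hypotheses involving the Julia Robinson number. It turns out that no hypothesis is needed.

\begin{thm}\label{define}
A single parameter-free formula in the language of rings defines $\N$ in every ring of totally real algebraic integers. The set $\N$ is also definable in $\cO_L$ for every totally imaginary quadratic extension $L$ of a totally real field. Hence all these rings have undecidable first-order theory.
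\end{thm}

The proof of Theorem \ref{define} is short and does not use the counting argument.

All algebraic numbers are taken in $\C$, all rings contain $1$, and conjugates are always conjugates over $\Q$. We write $|I|$ for the length of an interval $I$.

\section{Preliminaries}
\subsection{Algebraic integers in boxes}\label{boxes}
We often use the fact that an algebraic integer whose conjugates all have modulus less than $1$ is zero, because its norm is a rational integer.

\begin{lem}\label{box}
Let $F$ be a totally real number field with embeddings $\sigma_1,\ldots,\sigma_d$.
\begin{enumerate}
\item If $J_1,\ldots,J_d$ are intervals of length at most $\ell$, then at most $(\ell+1)^d$ elements $x\in\cO_F$ satisfy $\sigma_j(x)\in J_j$ for all $j$.
\item For each non-zero ideal $\mathfrak a\subset\cO_F$ there is $B>0$ with the following property. For all $r\geq1$ and $y\in\R^d$, every coset of $\mathfrak a$ in $\cO_F$ contains at least $r^d$ elements $x$ with $|\sigma_j(x)-y_j|\leq Br$ for all $j$.
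\end{enumerate}
\end{lem}
\begin{proof}
(1) Cut each $J_j$ into $\lfloor\ell\rfloor+1$ equal pieces, which have length less than $1$. Two integers that fall into the same piece for every $j$ are equal.

(2) The image of $\mathfrak a$ under $(\sigma_1,\ldots,\sigma_d)$ is a lattice in $\R^d$. So there is $B_0$ such that every closed cube of side $B_0$ meets every translate of this lattice. A cube of side $4B_0r$ contains $\lceil r\rceil^d$ disjoint closed cubes of side $B_0$. Take $B=2B_0$.
\end{proof}

By (1), a totally real number field has only finitely many integers of bounded width, up to translation by $\Z$. Thus the minimum defining $w(L/F)$ exists.

Kronecker's theorem states that an algebraic integer with all conjugates in $[-2,2]$ has the form $2\cos(2\pi k/m)$ with $\gcd(k,m)=1$. Such a number has $2\cos(2\pi/m)$ as a conjugate. Hence, for $u<2$, only finitely many algebraic integers have all their conjugates in $[-2,u]$. This gives the lower bound $2$ for the house and, after translation by $2$, the inclusion $A(R)\subset[4,\infty]$.

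\subsection{Logarithmic coordinates for polynomials}
Fix $a\in\R$, $c>0$ and $N\geq1$. To a monic real polynomial $P=X^N+e_1X^{N-1}+\cdots+e_N$ we attach, with $e_0=1$, the polynomial
\[
G_P(u)=u^NP(a+u^{-1}+c^2u)=\sum_{k=0}^Ne_ku^k(1+au+c^2u^2)^{N-k}=\sum_{k=0}^{2N}g_ku^k .
\]
Since $g_0=1$, we can define real numbers $b_k(P)$ by the expansion
\[
\log G_P(u)=\sum_{k\geq1}b_k(P)u^k .
\]
For $1\leq k\leq N$, the difference $g_k-e_k$ is an affine function of $e_1,\ldots,e_{k-1}$, and $b_k-g_k$ is a polynomial in $g_1,\ldots,g_{k-1}$. Therefore
\begin{equation}\label{triangular}
b_k(P)=e_k+\varphi_k(e_1,\ldots,e_{k-1})\qquad(1\leq k\leq N),
\end{equation}
where $\varphi_k$ is a real polynomial depending only on $a$, $c$, $N$ and $k$.

The next two lemmas relate the size of the $b_k(P)$ to the location of the roots. Both devices are known from the study of Weil polynomials. For the first, see the use of power sums by Lipnowski and Tsimerman \cite{LT18}. For the second, see DiPippo and Howe \cite{DH98} and the truncated exponentials of van Bommel, Costa, Li, Poonen and Smith \cite{BCLPS}. We include proofs in the form we need.

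\begin{lem}\label{necessary}
If all roots of $P$ lie in $[a-2c,a+2c]$, then $|b_k(P)|\leq2Nc^k$ for all $k\geq1$.
\end{lem}
\begin{proof}
Write the roots as $a+2c\cos\theta_j$ for $1\leq j\leq N$. Then
\[
G_P(u)=\prod_{j=1}^N(1-ce^{i\theta_j}u)(1-ce^{-i\theta_j}u),
\qquad\text{so}\qquad
b_k(P)=-\frac{2c^k}{k}\sum_{j=1}^N\cos k\theta_j .\qedhere
\]
\end{proof}

\begin{lem}\label{sufficient}
Let $B>0$ and $0<\rho<c$. There is $N_0=N_0(B,\rho,c)$ with the following property. If $N\geq N_0$ and $|b_k(P)|\leq B\rho^k$ for $1\leq k\leq N$, then $P$ has $N$ distinct roots in $(a-2c,a+2c)$.
\end{lem}
\begin{proof}
Fix $r$ with $1/c<r<1/\rho$, and put $M=B\sum_{k\geq1}(\rho r)^k$. The entire function
\[
h(u)=\exp\Big(\sum_{k=1}^Nb_k(P)u^k\Big)=\sum_{k\geq0}h_ku^k
\]
satisfies $e^{-M}\leq|h(u)|\leq e^M$ for $|u|\leq r$. Cauchy's estimate gives $|h_k|\leq e^Mr^{-k}$. Moreover $h_k=g_k$ for $k\leq N$. Put
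\[
H(u)=\sum_{k=0}^{N-1}g_ku^k+\tfrac12g_Nu^N .
\]
On the disc $|u|\leq1/c$ we have
\[
|h(u)-H(u)|\leq e^M\sum_{k\geq N}(cr)^{-k}.
\]
Choose $N_0$ so that the right side is less than $e^{-M}$ for $N\geq N_0$. Then $H$ has no zero on this disc, so it has a continuous argument $\vartheta(u)$ there with $\vartheta(0)=0$. As $H$ is real on the real axis, $\vartheta(\pm1/c)=0$.

The Laurent polynomial $u^{-N}G_P(u)=P(a+u^{-1}+c^2u)$ is invariant under $u\mapsto1/(c^2u)$. Hence $g_{N+j}=c^{2j}g_{N-j}$ for $0\leq j\leq N$. On the circle $|u|=1/c$, the terms $g_{N+j}u^j$ and $g_{N-j}u^{-j}$ are therefore complex conjugates. Taking $u=e^{-i\theta}/c$, we obtain
\[
P(a+2c\cos\theta)=2\operatorname{Re}\big(u^{-N}H(u)\big)=2c^N|H(u)|\cos\big(N\theta+\vartheta(u)\big).
\]
As $\theta$ runs from $0$ to $\pi$, the phase $N\theta+\vartheta(u)$ moves continuously from $0$ to $N\pi$. It takes each of the values $(j-\frac12)\pi$, $1\leq j\leq N$, at some point of $(0,\pi)$. These $N$ points are distinct, and they give $N$ distinct roots of $P$ in $(a-2c,a+2c)$.
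\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{level} and \ref{tower}}
\subsection{Proof of Theorem \ref{main} assuming Theorem \ref{tower}}
The following lemma passes from the finite stages to their union.

\begin{lem}\label{limit}
Let $K=\bigcup_nF_n$ be as in Theorem \ref{tower}, and let $J$ be a bounded interval.
\begin{enumerate}
\item If $s_n\geq|J|$ for all large $n$, then only finitely many elements of $\cO_K$ have all their conjugates in $J$.
\item If $I_n\subset J$ for infinitely many $n$, then infinitely many elements of $\cO_K$ have all their conjugates in $J$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Choose $m$ with $s_n\geq|J|$ for all $n>m$. An element of $\cO_K\setminus F_m$ lies in $\cO_{F_n}\setminus F_{n-1}$ for some $n>m$, so its width exceeds $|J|$. The elements in question thus belong to $\cO_{F_m}$, and Lemma \ref{box} (1) applies.

(2) The $\alpha_n$ are pairwise distinct, because $\alpha_n\in F_n\setminus F_{n-1}$.
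\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F_0$ be the given number field.

To construct $K$, apply Theorem \ref{tower} with
\[
s_n=t,\qquad I_n=(0,t+1/n).
\]
By Lemma \ref{limit}, the set $(\cO_K)_u$ is finite for $u\leq t$ and infinite for $u>t$. So $A(\cO_K)=(t,\infty]$.

To construct $K'$ when $t>4$, apply Theorem \ref{tower} with
\[
s_n=t-(t-4)/n,\qquad I_n=(0,t).
\]
Now $(\cO_{K'})_u$ is finite for $u<t$ and infinite for $u\geq t$, so $A(\cO_{K'})=[t,\infty]$. When $t=4$, take for $K'$ the field of all totally real numbers. It contains the integers $2+2\cos(2\pi/m)$, $m\geq3$, whose conjugates lie in $(0,4)$.
\end{proof}

\subsection{Proof of Theorem \ref{level}}
Let $\sigma_1,\ldots,\sigma_d$ be the embeddings of $F$. For an interval $I$, let $\cP_N(I)$ be the set of monic $P\in\cO_F[X]$ of degree $N$ such that, for every $j$, all roots of $\sigma_jP$ lie in $I$. If $P$ is irreducible over $F$ and $\alpha$ is a root, then the conjugates of $\alpha$ are exactly the roots of $\sigma_1P,\ldots,\sigma_dP$. We regard $P$ as the word $e_1e_2\cdots e_N$, and use \eqref{triangular} to count the ways of extending a prefix by one letter.

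\subsubsection{The upper bound}
\begin{prop}\label{upper}
Let $I$ be a closed interval of length $4c$, where $c\geq1$. Then, for all $N\geq1$,
\[
\#\cP_N(I)\leq(5N)^{dN}c^{dN(N+1)/2}.
\]
\end{prop}
\begin{proof}
Write $I=[a-2c,a+2c]$, and fix the coefficients $e_1,\ldots,e_{k-1}$ of $P\in\cP_N(I)$. Apply Lemma \ref{necessary} and \eqref{triangular} to $\sigma_jP$. They confine $\sigma_j(e_k)$ to an interval of length $4Nc^k$ determined by these coefficients. By Lemma \ref{box} (1), there are at most $(4Nc^k+1)^d\leq(5Nc^k)^d$ possibilities for $e_k$. Multiply over $1\leq k\leq N$.
\end{proof}

Fix $u\geq4$, and let $L\in\cE_p(F)$ satisfy $w(L/F)\leq u$. Choose $\beta\in\cO_L\setminus F$ with $w(\beta)\leq u$. Since $p$ is prime, $L=F(\beta)$. After adding a rational integer to $\beta$, we may assume that its smallest conjugate lies in $[0,1)$. All its conjugates then lie in one of the $p$ intervals
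\[
J_m=\Big[\frac mp,\ \frac{m+1}p+u\Big],\qquad 0\leq m<p,
\]
each of length $u+1/p$. So the minimal polynomial of $\beta$ over $F$ belongs to some $\cP_p(J_m)$. Each polynomial has $p$ roots, and Proposition \ref{upper} gives
\begin{equation}\label{sublevel}
\begin{split}
\#\{L\in\cE_p(F):w(L/F)\leq u\}
&\leq p^2(5p)^{dp}\Big(\frac{u+1/p}4\Big)^{dp(p+1)/2}\\
&=\exp\Big(\frac{dp^2}2\log\frac u4+O(p\log p)\Big).
\end{split}
\end{equation}
The implied constant depends only on $d$ and $u$. Taking $u=t$ yields the upper bound in \eqref{rate}.

\subsubsection{The lower bound}
The next proposition is a quantitative form, over $\cO_F$, of R. M. Robinson's theorem \cite{RR62} that an interval of length greater than $4$ contains infinitely many full sets of conjugate algebraic integers.

\begin{prop}\label{lower}
Let $I$ be an open interval of length $4c$, and let $1\leq\rho<c$. For all sufficiently large $N$, the set $\cP_N(I)$ contains at least $\rho^{dN(N+1)/2}$ polynomials that are irreducible over $F$.
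\end{prop}
\begin{proof}
Write $I=(a-2c,a+2c)$. Fix a non-zero prime ideal $\mathfrak p$ of $\cO_F$ and an element $\varpi\in\mathfrak p\setminus\mathfrak p^2$. Let $B$ be given by Lemma \ref{box} (2) for $\mathfrak a=\mathfrak p^2$, and let $N\geq N_0(B,\rho,c)$.

Choose $e_1,\ldots,e_N$ one after another, with $e_k\in\mathfrak p^2$ for $k<N$ and $e_N\in\varpi+\mathfrak p^2$, subject to
\[
\big|\sigma_j(e_k)+\varphi_k\big(\sigma_j(e_1),\ldots,\sigma_j(e_{k-1})\big)\big|\leq B\rho^k\qquad(1\leq j\leq d).
\]
Whatever the earlier choices were, Lemma \ref{box} (2) provides at least $\rho^{dk}$ choices for $e_k$. We obtain at least $\rho^{dN(N+1)/2}$ polynomials $P$. Each is Eisenstein at $\mathfrak p$, hence irreducible over $F$. By \eqref{triangular}, we have $|b_k(\sigma_jP)|\leq B\rho^k$ for all $j$ and all $k\leq N$. Lemma \ref{sufficient} now shows that $P\in\cP_N(I)$.
\end{proof}

Let $I$ be an open interval of length $t$, and fix $\rho$ with $s/4<\rho<t/4$. For a large prime $p$, choose one root of each polynomial given by Proposition \ref{lower} with $N=p$. This yields at least $\rho^{dp(p+1)/2}$ distinct algebraic integers $\alpha$, each of degree $p$ over $F$ and with all conjugates in $I$. For each of them, the field $L=F(\alpha)$ belongs to $\cE_p(F)$, and $w(L/F)\leq w(\alpha)<t$.

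A given $L$ has degree $dp$ over $\Q$. By Lemma \ref{box} (1) applied to $L$, it contains at most $(t+1)^{dp}$ of these integers. The number of distinct fields obtained is therefore at least
\begin{equation}\label{many}
\rho^{dp(p+1)/2}(t+1)^{-dp}=\exp\Big(\frac{dp^2}2\log\rho+O(p)\Big).
\end{equation}
Compare this with \eqref{sublevel} for $u=s$. Since $\rho>s/4$, for large $p$ at most half of these fields satisfy $w(L/F)\leq s$. The others satisfy $s<w(L/F)<t$ and are generated by an integer with all conjugates in $I$. Letting $p\to\infty$ and then $\rho\to t/4$ gives the lower bound in both assertions of Theorem \ref{level}.
\qed

\subsection{Proof of Theorem \ref{tower}}
Suppose that $F_{n-1}$ has been constructed. Apply Theorem \ref{level} with $F=F_{n-1}$, $s=s_n$, $t=|I_n|$ and the interval $I_n$. For every sufficiently large prime $p$, it provides a field $F_n\in\cE_p(F_{n-1})$ satisfying (1) and (2). This constructs the tower by induction.

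For the last assertion, carry out the construction along a binary tree, level by level, giving each field two successors. As all large primes are allowed at each step, we can avoid the primes dividing $[F_0:\Q]$ and never use a prime twice. Each infinite branch gives a field $K$. The set of primes that divide the degree of some number field in $K$ is an isomorphism invariant of $K$, and it determines the branch.
\qed

\section{Proofs of Corollaries \ref{neither} and \ref{house}}
\subsection{Proof of Corollary \ref{neither}}
Let $(s_n,t_n)_{n\geq1}$ list all pairs of rational numbers $(s,s')$ with $t<s<s'$, each pair occurring infinitely often. Apply Theorem \ref{tower} with $F_0=\Q$ and $I_n=(0,t_n)$, and put $R=\cO_K$. By Lemma \ref{limit} (1), the set $R_t$ is finite.

Let $t\leq u<v$. There are infinitely many $n$ with $u<s_n<t_n<v$. For each of them $\alpha_n\in R_v$, while $w(\alpha_n)>s_n>u$ shows that $\alpha_n\notin R_u$. Thus $R_v\setminus R_u$ is infinite. Taking $u=t$, we also get $A(R)=(t,\infty]$.
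\qed

\subsection{Proof of Corollary \ref{house}}
Apply Theorem \ref{tower} with $F_0=\Q$, $s_n=2t$ and $I_n=(-t-1/n,\,t+1/n)$. By Lemma \ref{limit}, the ring $\cO_K$ has finitely many elements of house at most $t$. For every $u>t$, it has infinitely many elements of house less than $u$.
\qed

\section{Definability in totally real and totally imaginary rings}
\subsection{Proof of Theorem \ref{define}}
As in \cite{JR62}, we express positivity by sums of squares and code finite sets by G\"odel's divisibility device. The new observation is that a sufficiently large code for $\{1,\ldots,n\}$ admits no other algebraic integer with all conjugates in $[1,n]$. This holds even when the ring has infinitely many such integers.

\begin{prop}\label{code}
Let $R$ be a ring of algebraic integers. Suppose that a set $T\subset R$ is definable without parameters, contains $\Z$, and consists of totally real numbers. Then $\N$ is definable in $R$ without parameters, by a formula that depends only on the formula defining $T$.
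\end{prop}
\begin{proof}
Write $y\succeq0$ if $y$ is a sum of four squares of elements of $T$. This is a definable condition, and it implies that all conjugates of $y$ are real and non-negative. By Lagrange's theorem, it holds for all non-negative rational integers. Let $\Phi(x)$ be the formula
\[
x-1\succeq0\quad\wedge\quad n-x\succeq0\quad\wedge\quad(1+gx)\mid D,
\]
in which $n$, $g$ and $D$ are further variables. We claim that $\N$ is defined by
\[
\Psi(n):\qquad\exists g\,\exists D\ \Big[\Phi(1)\ \wedge\ \forall x\,\big((\Phi(x)\wedge x\neq n)\rightarrow\Phi(x+1)\big)\Big].
\]

Suppose that $\Psi(n)$ holds for some $n\in R\setminus\N$. By induction, $\Phi(m)$ holds for every $m\in\N$. Then $n-m$ is real and non-negative for every $m\in\N$, which is impossible.

Conversely, let $n\in\N$, and put
\[
g=n^n,\qquad D=\prod_{m=1}^n(1+gm).
\]
It suffices to show that $\Phi(x)$ holds exactly for $x\in\{1,\ldots,n\}$. These numbers clearly satisfy $\Phi$. Suppose that $\Phi(x)$ holds, so that all conjugates of $x$ lie in $[1,n]$, and put $y=1+gx$. Since $x(1+gm)=(x-m)+my$, we have
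\[
x^nD\equiv\prod_{m=1}^n(x-m)\pmod{yR}.
\]
As $y$ divides $D$, the number $z=y^{-1}\prod_{m=1}^n(x-m)$ belongs to $R$. Every conjugate of $z$ has modulus at most $(n-1)^n/(1+n^n)<1$. Hence $z=0$, and $x\in\{1,\ldots,n\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{define}]
For a ring $R$ of totally real algebraic integers, apply Proposition \ref{code} with $T=R$.

Now let $L$ be a totally imaginary quadratic extension of a totally real field $K$. If $K=\Q$, then $L$ is a number field, and the assertion is J. Robinson's theorem \cite{JR59} that $\N$ is definable in the ring of integers of every number field. Assume $K\neq\Q$. We construct $T$ from units, following the ideas of \cite{Spr24} and \cite{MRS24}.

Let $\tau$ be the non-trivial automorphism of $L/K$. Every embedding of $L$ in $\C$ transforms $\tau$ into complex conjugation. Put
\[
U=\{\varepsilon\in\cO_L^\times:\varepsilon\equiv1\bmod3\cO_L\}.
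\]
For $\varepsilon\in U$, the number $\zeta=\varepsilon/\tau(\varepsilon)$ belongs to $U$, and all its conjugates have modulus $1$. So $(\zeta-1)/3$ is an algebraic integer whose conjugates have modulus at most $2/3$. Hence $\zeta=1$, and $U\subset K$. Consider the definable set
\[
T=\big\{x\in\cO_L:\ \forall\varepsilon\in U\ \exists\delta\in U\quad(\varepsilon-1)^2\mid\delta-1-(\varepsilon-1)x\big\}.
\]
It contains every $m\in\Z$, as the choice $\delta=\varepsilon^m$ shows.

Let $x\in T$ and $\varepsilon\in U\setminus\{1\}$. Apply $\tau$ to the divisibility relation and subtract. Since $\tau$ fixes $\varepsilon$ and $\delta$, we find that $\varepsilon-1$ divides $x-\tau(x)$. By Dirichlet's unit theorem, $K$ has a unit of infinite order. For each $m\in\N$, some positive power $\varepsilon$ of this unit is congruent to $1$ modulo $3m$. Thus $x-\tau(x)$ is divisible by every $m\in\N$, and so it is zero. We conclude that $\Z\subset T\subset K$, and Proposition \ref{code} applies.

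Finally, a ring in which $\N$ is definable interprets the arithmetic of the natural numbers, so its theory is undecidable.
\end{proof}

\subsection{Isolation}
Corollary \ref{neither} gives rings of integers without the isolation property. We have not been able to produce rings of integers that have it.

\begin{con}
For every real $t\geq4$ there is a totally real field $K$ such that $A(\cO_K)=(t,\infty]$ and $\cO_K$ has the isolation property.
\end{con}

The comparison of \eqref{sublevel} with \eqref{many} excludes new integers that are appreciably narrower than the chosen generator. For the conjecture one would also have to control those that are slightly wider. These are more numerous than the generators themselves, so the same comparison says nothing about them.

\end{document}
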